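\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dimo}{\noindent\emph{Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\varepsilon}
\newcommand{\Sp}{\mathbb S}

\begin{document}

\title{\bf Simplifying triangulations and crystallizations\\ of the 3-sphere by polynomially many moves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every triangulation of the 3-sphere with $N$ tetrahedra can be turned into the standard one by $O(N^9)$ Pachner moves. The earlier bounds of Mijatovi\'c and King are exponential in $N^2$. As a consequence, every 4-coloured graph of order $2p$ representing the 3-sphere reduces to the order two graph by $O(p^9)$ dipole moves.

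The main step is a structure theorem for minimal normal spheres, obtained from Brouwer's lemma on plane homeomorphisms. It allows us to cut along a sphere with exponentially many discs while using only triangulations of polynomial size.
\end{abstract}

\section{Introduction and main results}

Catalogues of PL manifolds are usually classified by means of combinatorial moves. Two triangulations of the same closed manifold are related by \emph{Pachner moves} \cite{Pachner}, and two edge-coloured graphs representing it are related by \emph{dipole moves} \cite{FG}. Neither theorem says how many moves are needed.

This question arises twice in the census of PL 4-manifolds by Casali and Cristofori \cite{CC}. Their classification rests on 4-dimensional moves, for whose number they point out that no bound is available; by Markov's theorem \cite{Markov}, no computable bound can hold for all 4-manifolds. The generation of the census rests on moves too. A 5-coloured graph represents a closed 4-manifold exactly when all its 4-residues represent $\Sp^3$, and this is tested in \cite{CC} by simplifying the residues.

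The present paper concerns this second occurrence, which is a basic problem in its own right: \emph{can every triangulation of $\Sp^3$ be simplified by polynomially many moves?} Starting from the recognition algorithm of Rubinstein and Thompson \cite{Rubinstein,Thompson}, Mijatovi\'c \cite{Mij} proved that $2^{O(N^2)}$ Pachner moves suffice for a triangulation with $N$ tetrahedra. King \cite{King} obtained a bound of the same form for edge contractions and expansions. To our knowledge no subexponential bound has been proved, although experiments suggest that far fewer moves are needed \cite{Burton} and the recognition problem lies in NP \cite{Schleimer}; see \cite{TT} for recent work on the complexity of moving between triangulations. The analogous question for Reidemeister moves on the unknot was settled by Lackenby \cite{Lackenby}.

We answer the question affirmatively. Triangulations are not required to be simplicial, and $T_0$ denotes the double of a tetrahedron.

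\begin{theorem}\label{T1}
There is a constant $C$ such that every triangulation of $\Sp^3$ with $N$ tetrahedra can be transformed into $T_0$ by at most $CN^9$ Pachner moves.
\end{theorem}

In crystallization theory the result takes the following form.

\begin{theorem}\label{T2}
There is a constant $C'$ such that every 4-coloured graph of order $2p$ representing $\Sp^3$ can be transformed into the order two graph by at most $C'p^9$ dipole moves.

Hence a 5-coloured graph of order $2p$ represents a closed PL 4-manifold if and only if each of its 4-residues reduces to the order two graph within $C'p^9$ dipole moves.
\end{theorem}

We cut along a normal or almost normal sphere $\Sigma$, which may have exponentially many cells. These cells lie in $O(N)$ stacks of parallel copies, and the \emph{depth} of a cell is its distance from the ends of its stack. For a suitably minimal $\Sigma$, we show that each component of the part of depth at least $d$ is contractible and meets only polynomially many cells of depth less than $2d$ (Sections~\ref{S3} and~\ref{S4}). Stacks of such components can therefore be treated as single 3-cells. Halving $d$ costs polynomially many moves, and after $O(N)$ halvings $\Sigma$ becomes a subcomplex (Section~\ref{S5}). Both theorems are proved in Section~\ref{S6}.

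Several ingredients come from earlier work. Proposition~\ref{minimal} is a variant of the analysis of exchange annuli by Jaco and Tollefson \cite{JT}, together with the estimate of Hass, Lagarias and Pippenger \cite{HLP}. The reduction of the number of tetrahedra is the cutting, or crushing, of Matveev \cite{Matveev}, Casson, and Jaco and Rubinstein \cite{JR}. Moving a whole stack at once is an idea of Agol, Hass and Thurston \cite{AHT} and of Lackenby \cite{Lackenby}, who also uses minimality to exclude large periodic regions. The new ingredients are the decomposition by depth and Proposition~\ref{key}.

\section{Basic notions: cell decompositions and moves}\label{S2}

We work in the PL category, in the oriented 3-sphere. All constants implicit in $O(\cdot)$ are universal.

A \emph{triangulation} is obtained from finitely many tetrahedra by pairing their faces. A \emph{Pachner move} replaces $k$ distinct tetrahedra, arranged as $k$ facets of a 4-simplex, by the remaining $5-k$ facets ($1\le k\le4$). We write $\dist$ for the least number of moves relating two triangulations.

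A \emph{cell decomposition} $\mathcal C$ is obtained in the same way from 3-balls whose boundaries are divided into polygons; monogons and bigons are allowed. When a cell is regarded as a ball, we mean the ball before its boundary identifications. The barycentric subdivision $\mathcal C'$ is a triangulation, and the \emph{size} $|\mathcal C|$ is its number of tetrahedra. Distances between cell decompositions are those between their barycentric subdivisions. For triangulations this changes $\dist$ only by a linear term, by (i) below. A decomposition and its dual have the same barycentric subdivision.

We use the relative form of Pachner's theorem \cite{Casali}:
\begin{itemize}
\item[(R)] two simplicial triangulations of a compact PL manifold which agree on the boundary are related by Pachner moves in the interior.
\end{itemize}
Thus a retriangulation of bounded size, relative to the boundary, costs $O(1)$ moves.

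\begin{proposition}\label{sub}
Let $\mathcal D$ be a subdivision of $\mathcal C$. Suppose that the decomposition induced on each 3-cell of $\mathcal C$ either has collapsible barycentric subdivision or has size $O(1)$. Then $\dist(\mathcal C,\mathcal D)=O(|\mathcal D|)$.
\end{proposition}

\dimo We recall three standard facts.

(i) \emph{A barycentric subdivision costs linearly many moves.} First make a 1-4 move in every tetrahedron. Then star each old triangle, by a 1-4 and a 2-3 move. Finally star each old edge, of current degree $k$, by a 1-4 move, $k-2$ moves 2-3 and a 3-2 move.

(ii) \emph{A shellable 3-ball becomes the cone on its boundary by one move per tetrahedron.} Star the first tetrahedron. Each subsequent one meets the cone in one, two or three faces, and is absorbed by a 2-3, 3-2 or 4-1 move.

(iii) \emph{The second barycentric subdivision of a collapsible simplicial 3-ball is shellable.} Order the simplices by reversing the collapse, putting each free face just after its coface, and consider the stars of their barycentres. As in the proof of the regular neighbourhood theorem \cite{RS}, each star meets the union of the earlier ones in a disc contained in its link. A shelling of this disc extends to the link \cite{DK}, and coning continues the shelling of the ball.

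Now pass from $\mathcal C$ to $\mathcal D$ by subdividing the cells of dimension $i=1,2,3$ in turn. At stage $i$, the barycentric subdivision changes inside balls with disjoint interiors, relative to their boundaries. These balls are the joins of the $i$-cells with spheres of dimension $2-i$. Subdivided intervals and discs are collapsible. So each ball, both before and after the change, is collapsible, unless it has bounded size. One further barycentric subdivision makes the balls simplicial, and two more make the collapsible ones shellable. The statement follows from (i), (ii) and (R). \qed

The collapsibility hypothesis holds when a 3-cell is cut as a cone, or as the product of a subdivided disc and a subdivided interval. It is not affected by further subdivision of the 2-skeleton.

To form the \emph{connected sum} $T\#U$ of two triangulations, subdivide one tetrahedron of each by a fixed pattern having a tetrahedron in its interior. Remove the two interior tetrahedra, and glue along the holes consistently with the orientations.

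\begin{proposition}\label{sum}
Up to linearly many moves, the connected sum is independent of the choices and associative, and $T_0$ is neutral. Moreover,
$$\dist(T_1\#U,T_2\#U)=O\big(\dist(T_1,T_2)+|T_1|+|T_2|+|U|\big).$$
\end{proposition}

\dimo Apply (R) to a ball with a hole. It costs $O(1)$ moves to relabel the hole by a rotation, to carry it to an adjacent tetrahedron, or to perform a Pachner move involving the tetrahedron which contains it. Finally, $T_0\#U$ differs from $U$ inside a ball of bounded size. \qed

\section{Minimal normal spheres}\label{S3}

Let $T$ be a triangulation of $\Sp^3$ with $N$ tetrahedra. A closed embedded surface is \emph{2-normal} if it meets each tetrahedron in normal triangles, quadrilaterals and octagons, and \emph{normal} if there are no octagons (see \cite{Matveev}). Its cells will be called \emph{points}, \emph{arcs} and \emph{discs}. Vertex links are called \emph{trivial} spheres.

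A 2-normal surface $F$ is determined by its coordinates, i.e.\ by the number of its discs of each type. Let $q(F)$ be the vector of its non-triangular coordinates. We use two known facts.
\begin{itemize}
\item[(N1)] Two 2-normal surfaces with no trivial components and with the same $q$ have the same coordinates. Indeed, by the matching equations their difference is a combination of vertex links. In particular, a connected surface with $q=0$ is trivial.
\item[(N2)] A one-vertex triangulation of $\Sp^3$ contains a non-trivial normal sphere or a 2-normal sphere with exactly one octagon (\cite{Rubinstein,Thompson}; see \cite[Chapter 5]{Matveev} and \cite{JR}).
\end{itemize}

The following complement to (N2) is an instance of the barrier arguments of \cite{JR}. A tetrahedron $abcd$ is \emph{folded} if $acd$ is glued to $bcd$ by the map fixing $cd$.

\begin{proposition}\label{easy}
If $T$ has more than one vertex, or has a folded tetrahedron, then either $T$ contains a non-trivial normal sphere or $\dist(T,T_0)=O(N)$.
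\end{proposition}

\dimo If there is a folded tetrahedron, erase its interior edge and triangle, and cut the resulting ball into two cones along a monogon bounded by the loop $ab$. Call the result $\bar T$; otherwise let $\bar T=T$. By Proposition~\ref{sub}, $\dist(T,\bar T)=O(N)$.

Start from a spanning tree of the 1-skeleton of $\bar T$. As long as possible, add a closed 2-cell of which at most one side, counted with multiplicity, is missing. Then add the 3-cells whose boundaries are present. The resulting complex $K$ is simply connected and contains an edge at every vertex.

If $K\ne\bar T$, a regular neighbourhood of $K$ has non-empty boundary, consisting of spheres. In each tetrahedron $K$ is a union of disjoint faces, and each of the two cones either lies in $K$ or meets it in the apex and the base. So these spheres are normal in $T$. They are non-trivial because they miss an edge at every vertex.

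If $K=\bar T$, the tree and the 2-cells which brought in new edges form a collapsible complex $K_0$ containing all edges. The complement of $K_0$ is acyclic, so the remaining 2-cells are dual to a tree. Hence $\bar T$ minus an open 3-cell is collapsible. Subdivide that cell into a smaller copy and a collar. We obtain a subdivision of a bounded decomposition with two 3-cells, and Proposition~\ref{sub} applies. \qed

Fix a non-trivial 2-normal sphere $F$. Order the vectors $q$ first by the sum of their entries and then lexicographically. \emph{From now on, $\Sigma$ is a sphere with least $q$ among the non-trivial 2-normal spheres whose non-triangular disc types all occur in $F$.}

Let $\widehat\Sigma$ be the disjoint union of $\Sigma$ and of one link of each vertex. Two cells are \emph{parallel} if they are points on the same edge of $T$, or arcs or discs of the same type. The regions between consecutive parallel cells of $\widehat\Sigma$ form an interval bundle over a finite 2-complex $\mathcal K$, which we identify with its middle section. A \emph{core} is a component of a tetrahedron minus $\widehat\Sigma$ which neither contains a vertex nor lies between parallel discs.

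\begin{proposition}\label{minimal}\
\begin{itemize}
\item[(a)] $\Sigma$ has $2^{O(N)}$ cells.
\item[(b)] Each side of $\Sigma$ contains a core, and each component of $\mathcal K$ is contractible.
\end{itemize}
\end{proposition}

\dimo (a) Consider the cone of non-negative solutions of the matching equations supported on the disc types of $F$. The Euler characteristic is linear, so it is positive on some extremal ray. By Cramer's rule this ray has a non-zero integer point with entries $2^{O(N)}$. The corresponding surface has a sphere component. That sphere is non-trivial, because $F$ omits some triangle type at each vertex. Thus the entries of $q(\Sigma)$ are $2^{O(N)}$. The sphere $\Sigma$ also omits a triangle type at each vertex, so the matching equations bound its remaining coordinates.

(b) If one side had no core, then $\Sigma$ would be parallel to a vertex link or would bound an interval bundle over $\mathbb{RP}^2$. Both are impossible. Each component of $\mathcal K$ therefore thickens to a surface with boundary, and it suffices to prove that every simple cycle of $\mathcal K$ is null-homotopic.

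Let $\mathcal N$ be a thin neighbourhood of the union of $\widehat\Sigma$ and the interval bundle, with its natural fibration by intervals. It contains no vertex and no entire core. A closed surface in $\mathcal N$ transverse to the fibres is 2-normal, with disc types among those of $\widehat\Sigma$. Its coordinates determine how often it meets each fibre.

Let $A$ be the bundle over a simple cycle. It is not a M\"obius band, since capping it by a disc in $\widehat\Sigma$ would embed $\mathbb{RP}^2$ in $\Sp^3$. So $A$ is an annulus. No two arcs of the vertex links are parallel, so at least one boundary curve of $A$ lies on $\Sigma$. Below, we join along $A$ two subsurfaces which leave it on opposite sides, and tilt $A$ to make the result transverse to the fibres.

Suppose first that $A$ joins $\Sigma$ to a link. It divides $\Sigma$ into discs $D_1,D_2$ and the link into discs $E_1,E_2$, where $D_i$ and $E_i$ are on the same side of $A$. The vectors $q$ of the spheres $D_1\cup A\cup E_2$ and $D_2\cup A\cup E_1$ add up to $q(\Sigma)$. By minimality one of them vanishes; say that $D_1$ consists of triangles. A triangle having one arc next to the link is itself next to the link. Proceeding from $\partial D_1$, we see that all of $D_1$ is next to the link, and so the cycle is null-homotopic.

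Now suppose that $\partial A$ divides $\Sigma$ into discs $D,D'$ and an annulus $E$. If $D$ and $D'$ leave $A$ on opposite sides, we get a sphere $D\cup A\cup D'$ and a torus $E\cup A$ whose vectors $q$ add up to $q(\Sigma)$. By (N1), the vector of the torus is neither $0$ nor $q(\Sigma)$. Then the sphere contradicts minimality.

So $D$ and $D'$ leave $A$ on the same side. Let $X$ be the sphere obtained from $\Sigma$ by replacing $D'$ with $A$ and a parallel copy of $D$, and define $Y$ symmetrically. Then
$$q(X)+q(Y)=2q(\Sigma).$$
If one summand were zero, (N1) would make the other sphere consist of two copies of $\Sigma$. Hence both are non-trivial, and minimality and (N1) show that $X$ has the coordinates of $\Sigma$. Modulo 2, the cycle $X+\Sigma$ is homologous in $\mathcal N$ to the sphere $S=D\cup A\cup D'$. Two points outside $\mathcal N$ can be joined by a path meeting $\mathcal N$ in whole fibres, and such a path meets $X$ and $\Sigma$ equally often. Therefore $S$ does not separate them.

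The side of $\Sigma$ not containing $A$ has a core. So the side of $S$ lying between $D$ and $D'$ has no core and no vertex. Each disc of $D$ thus faces a parallel disc on that side, and the cycle is null-homotopic. \qed

A \emph{stack} is a parallelism class of cells of $\Sigma$. There are at most
$$n=17N$$
stacks, and each is linearly ordered. Co-orient $\Sigma$ towards one of its sides. For a cell $c$ and an integer $h$, let $c+h$ be the cell, if it exists, lying $h$ places from $c$ in its stack, in the direction of the co-orientation at $c$. When $c+h$ exists, the same shift carries the faces of $c$ to those of $c+h$. Co-orientations alternate along a stack, so that
$$(c+h)+k=c+(h+k)\quad(h\text{ even}),\qquad (c+h)+h=c\quad(h\text{ odd}).$$

Thickening the edges and triangles of $T$ divides $\Sigma$ into closed polygonal \emph{handles} $H(c)$, one for each cell $c$. For a subcomplex $K$, the union $H(K)$ of its handles is a regular neighbourhood of $K$. If $K+h$ exists, the shift extends to a homeomorphism $H(K)\to H(K+h)$. For even $h\neq0$ it preserves orientation and has no fixed point.

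\begin{definition}
The \emph{depth} of a cell $c$ is the largest $d$ such that both $c+d$ and $c-d$ exist. The depth of a subcomplex is the least depth of its cells. The cells of depth at least $d$ form a subcomplex $\Sigma^d$.
\end{definition}

At most $2nd$ cells have depth less than $d$, and a shift by $h$ changes depth by at most $|h|$.

\begin{proposition}\label{discs}
Let $d\ge1$. Every simple cycle in $\Sigma^d$ bounds in $\Sigma^d$ the smaller of its two sides, measured by the number of discs. Hence each component $K$ of $\Sigma^d$ is contractible, and $H(K)$ is a closed disc. Moreover, $K\pm1$ is disjoint from $K$.
\end{proposition}

\dimo By Proposition~\ref{minimal}(b), the bundle over each component of $\mathcal K$ is a product with two disjoint contractible ends. This gives the last assertion. It also shows that a simple cycle $\alpha$ for which $\alpha+1$ exists bounds a disc $D$ such that $D+1$ exists and is disjoint from $D$. These two discs have equally many cells, so they are the smaller sides of $\alpha$ and $\alpha+1$. The same holds for $-1$. Repeating this $d$ times in each direction proves the first assertion. Finally, $\Sigma^d\ne\Sigma$, and a proper simply connected subcomplex of a 2-sphere is contractible. \qed

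\section{Returns and their depth}\label{S4}

In this section all paths are made of arcs of $\Sigma$, and all shifts are even.

\begin{definition}
A \emph{return} of shift $\delta>0$ is a path from a point $x$ to $x+\delta$. If it has depth $d$, its \emph{ratio} is $d/\delta$.
\end{definition}

We use Brouwer's lemma in the following form (see \cite{Brown,Franks}): \emph{if $f$ is an orientation-preserving homeomorphism of the plane without fixed points, and an arc $\alpha$ is disjoint from $f(\alpha)$, then $\alpha$ is disjoint from $f^m(\alpha)$ for every $m\ne0$.}

\begin{proposition}\label{chord}
Let $\e>0$ be even, and let $S\subset\Sigma^{2\e}$ be a connected subcomplex containing $y,y+\e,\dots,y+m\e$, with $m\ge1$. Then every path $\pi\subset S$ from $y$ to $y+m\e$ contains two points $z$ and $z+\e$.
\end{proposition}

\dimo The connected set $S\cup(S+\e)$ lies in a component $K$ of $\Sigma^\e$. Extend the shift by $\e$ from the disc $D=H(K)$ to an orientation-preserving homeomorphism $f$ of $\Sigma$. It has fixed points, but none in $D$. The component of $\Sigma\setminus\operatorname{Fix}f$ containing $D$ is invariant, since $f(D)$ meets $D$, and its universal cover is a plane.

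Lift $D$ to this plane, and write $\tilde z$ for the lift of $z\in D$. Choose the lift $\tilde f$ which sends $\tilde y$ to $\widetilde{y+\e}$. It has no fixed points, and by connectedness $\tilde f(\tilde z)=\widetilde{z+\e}$ for all $z\in S$. Thus $\tilde\pi$ contains an arc from $\tilde y$ to $\tilde f^m(\tilde y)$. By Brouwer's lemma $\tilde\pi$ meets $\tilde f(\tilde\pi)$. So the subcomplexes $\pi$ and $\pi+\e$ share a point. \qed

\begin{proposition}\label{key}
Every return has ratio $O(N^5)$.
\end{proposition}

\dimo Put
$$\ell=28n,\qquad R=200\ell^2,\qquad \lambda=2R+2.$$
Let $\tau$ be the largest ratio of a return, and suppose for a contradiction that
\begin{equation}\label{big}
\tau\ge192\,n\lambda(2R+1).
\end{equation}
Among the returns of ratio $\tau$ choose one, $\gamma$, with the fewest arcs. It is a simple path from $x$ to $x+\delta$, of depth $d=\tau\delta$. Its translates line up to form a long path. We shall show that balls centred on this path grow quadratically, and that $\Sigma$ has too few arcs of small depth to allow this.

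\medskip\noindent\emph{Step 1. If $|h|,|h'|\le d/2$ and $x+h$, $x+h'$ lie in the same component of $\Sigma^{2\delta}$, then $h\equiv h'\pmod\delta$.}

Suppose not. Using translates of $\gamma$, we may assume $0\le h<h'<\delta$. Put $\eta=h'-h$ and $\e=\gcd(\eta,\delta)\le\delta/2$. Translating the given path joins $x+k$ to $x+k+\eta$ in $\Sigma^\delta$, for all even $k$ with $0\le k<\delta$. Translating $\gamma$ joins $x+k$ to $x+k-\delta$ in $\Sigma^\delta$, for $\delta\le k<\delta+\eta$. Rotation by $\eta$ modulo $\delta+\eta$ is transitive on the multiples of $\e$. So $x,x+\e,\dots,x+\delta$ and $\gamma$ lie in one component of $\Sigma^\delta$. By Proposition~\ref{chord}, $\gamma$ contains a return of shift $\e$. Its ratio exceeds $\tau$, which is impossible.

\medskip\noindent\emph{Step 2. The path $\gamma$ has at most $\ell$ arcs of depth at most $3d$.}

Suppose that $\gamma$ contains arcs $e$ and $e+k$ with $0<k\le d/2$. Then $\gamma$ meets $\gamma+k$, so $k=m\delta$ by Step 1. Let $z\ne x$ be an endpoint of $e$. Apply Proposition~\ref{chord}, with $S=\bigcup_{i=0}^m(\gamma+i\delta)$, to the proper subpath of $\gamma$ between $z$ and $z+k$. It contains a return of shift $\delta$, against the choice of $\gamma$. So two arcs of $\gamma$ in the same stack and of the same parity are more than $d/2$ apart. There are $n$ stacks, two ends and two parities, and each choice allows at most seven arcs of depth at most $3d$.

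\medskip
Call an arc \emph{light} if its depth is at most $2d$. The \emph{length} $|\pi|$ of a path is its number of light arcs, with multiplicity; this defines a pseudo-distance between points. Call a path \emph{deep} if its depth is at least $\lambda\delta$. Call a point \emph{bad} if it belongs to a closed cell of depth less than $\lambda\delta$.

In all, there are at most $6nd$ light arcs and at most $16n\lambda\delta$ bad points. By Step 1, the $\delta/2$ points $x+h$ with $0\le h<\delta$ lie in distinct components of $\Sigma^{2\delta}$. We may therefore fix $h$ so that the component $U$ of $x+h$ has at most three times the average number of each:
\begin{equation}\label{count}
U\text{ has at most }36n\tau\text{ light arcs and at most }96n\lambda\text{ bad points.}
\end{equation}

Put $y_i=x+h+i\delta$ and $\gamma_i=\gamma+h+i\delta$, so that $\gamma_i$ joins $y_i$ to $y_{i+1}$. The depth of $\gamma+k$ has the form $\min(a-k,b+k)$, with $\min(a,b)=d$. Maximality of $\tau$, applied to $\gamma\pm2$, gives $a,b\le d+2$. Hence the deep paths $\gamma_i$ are consecutive, lie in $U$, and number at least $2(\tau-\lambda)-1\ge\tau$. Let $I$ be the interval of indices of their endpoints. The next translate at each end exists and contains a bad point. All these paths, including the last two, are shifts of $\gamma$ by at most $d$. By Step 2 each has length at most $\ell$.

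\medskip\noindent\emph{Step 3. If a deep path $\pi$ joins $y_i$ to $y_j$, with $i,j\in I$ and $|\pi|\le2R$, then $|i-j|\le|\pi|$.}

If $i\neq j$, Proposition~\ref{chord} gives a subpath from some $z$ to $z\pm\delta$. Delete it, and shift the remaining final part by $\mp\delta$. The result joins $y_i$ to $y_{j\mp1}$. After at most $2R$ such operations, the path and the relevant $\gamma_k$ still have depth at least $2\delta$, so the operation can be repeated unless the endpoints coincide.

By maximality of $\tau$, each deleted subpath has an arc of depth at most $d$. This arc has been shifted by at most $2R\delta\le d$, so it comes from a light arc of $\pi$. Hence the operation cannot be performed $|\pi|+1$ times, and the claim follows.

\medskip\noindent\emph{Step 4. There are at least $\tau/(6R)$ disjoint balls of radius $R$, centred at points $y_i$ with $i\in I$, which contain no bad point.}

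Suppose that $y_i$ is within distance $R$ of a bad point. Stopping at the first bad point gives a deep path of length at most $R$ from $y_i$ to a bad point of $U$. By Step 3, each bad point is reached in this way from at most $2R+1$ indices. By (\ref{big}) and (\ref{count}), at least $\tau/2$ indices remain. Among them choose at least $\tau/(6R)$ which differ pairwise by more than $2R$. Their balls are disjoint by Step 3.

\medskip\noindent\emph{Step 5. Each of these balls contains at least $R^2/(10\ell)$ light arcs.}

Let $y_i$ be the centre. For $0\le r<R$, let $K_r$ consist of the cells all of whose points are within distance $r$ of $y_i$. It is connected and lies in a component $V$ of $\Sigma^{\lambda\delta}$. By Proposition~\ref{discs}, $\Sigma\setminus V$ is connected. All bad points lie in its closure and outside $K_r$, so they lie in a single component $O$ of $\Sigma\setminus K_r$.

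Since $K_r$ is connected, exactly one boundary circle of $H(K_r)$ lies in $O$. Let $m_r$ be the number of arcs crossed by this circle. They are the arcs joining $K_r$ to a point of $O$. They are light, with endpoints at distances $r$ and $r+1$ from $y_i$. Consecutive ones lie on a common disc which meets $K_r$. Hence any two of their endpoints are joined by a deep path of length at most $8m_r$.

Starting at $y_i$, follow $\gamma_i,\gamma_{i+1},\dots$ up to the first bad point. On the way we cross the circle, say in $\gamma_j$. Similarly, going backwards we cross it in some $\gamma_{k-1}$. Then $j,k\in I$, and
$$r\le(j-i+1)\ell,\qquad r\le(i-k+1)\ell.$$
There is a deep path from $y_k$ to $y_j$ of length at most $8m_r+2\ell$. By Step 3, either $8m_r+2\ell>2R$ or $8m_r+2\ell\ge j-k\ge2r/\ell-2$. In both cases $m_r\ge r/(4\ell)-\ell$. Summing,
$$\sum_{r=0}^{R-1}m_r\ \ge\ \frac{R(R-1)}{8\ell}-R\ell\ \ge\ \frac{R^2}{10\ell}.$$

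\medskip
By Steps 4 and 5, $U$ contains at least $\tau R/(60\ell)>3\ell\tau>36n\tau$ light arcs. This contradicts (\ref{count}). \qed

\begin{proposition}\label{small}
For every $d\ge1$, each component $K$ of $\Sigma^d$ meets only $O(N^6)$ closed cells of depth less than $2d$.
\end{proposition}

\dimo Sort these cells by stack, by parity, and by the choice of a corner lying in $K$. This gives $O(N)$ classes. Two cells $c,c+\delta$ of one class yield a return of shift $\delta$ in $K$, so $d/\delta=O(N^5)$. Each class therefore has $O(N^5)$ members. \qed

\section{Box decompositions}\label{S5}

We first extend $\mathcal K$ to a spine $P$ of the complement of $\Sigma$ and the vertices, as in \cite{Matveev}. The surface $\widehat\Sigma$ cuts each triangle of $T$ into three corners, some strips and one hexagon. In the hexagon draw a tripod ending at the midpoints of its three sides on edges of $T$. The tripods and the middle arcs of the strips form a graph on the boundary of each core. Let $P$ be the union of $\mathcal K$ and the cones on these graphs. There are three cases.
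\begin{itemize}
\item A tetrahedron containing only triangles has one core, whose graph is $K_4$.
\item A tetrahedron containing quadrilaterals has two cores, each with a theta graph.
\item A tetrahedron containing octagons has two cores. Each graph consists of two loops joined by an edge.
\end{itemize}
The \emph{singular graph} of $P$ joins the cone points to the centres of the hexagons. Its complement in $P$ is an open neighbourhood of $\mathcal K$, so it consists of open discs by Proposition~\ref{minimal}(b).

Cutting $\Sp^3$ along $P$ gives a ball around each vertex of $T$ and a collar $\Sigma\times J$, where $J=[-\frac12,\frac12]$. We choose the product structure compatibly with $T$ and with the shifts. Whenever $c\pm1$ exists, $H(c)\times\{\pm\frac12\}$ is glued to $H(c\pm1)\times\{\pm\frac12\}$ by the shift. We call the rest of $P$ its \emph{fixed part}. It comes from the ends of the stacks and from the vertex links. The handles and the singular graph divide it into polygons with $O(N)$ sides in all.

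Let $d\ge1$. The \emph{regions of level $d$} are the discs $H(K)$, for $K$ a component of $\Sigma^d$, and the single handles $H(c)$, for $c$ of depth less than $d$. They tile $\Sigma$. Two regions are \emph{consecutive} if a shift by $\pm1$ carries one onto the other. This arranges the regions in linear chains: no region is consecutive to itself, by Proposition~\ref{discs}, and no chain closes up, since stacks are finite.

\begin{definition}
A \emph{box} of level $d$ is the union of the sets $Q_i\times J$ over a run $Q_1,\dots,Q_m$ of consecutive regions of level $d$. It is a copy of $Q_1\times[0,m]$, and $Q_1$ is its \emph{base}.
\end{definition}

A partition of all the regions of level $d$ into runs determines a cell decomposition of $\Sp^3$, called a \emph{box decomposition}.
\begin{itemize}
\item The 3-cells are the boxes and the vertex balls.
\item The horizontal 2-cells are the polygons of the fixed part, and the components of the overlaps between ends of boxes along the rest of $P$. Such an overlap is a single handle or has the form $H((K\pm1)\cap K')$. Its components are discs, because every simple cycle of $(K\pm1)\cap K'$ bounds its smaller side in both complexes. The edges of these 2-cells are the sides of handles on their boundaries.
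\item The vertical 2-cells are the rectangles into which the lateral surfaces of the boxes are cut by the horizontal edges and by the vertical lines through corners of handles.
\end{itemize}
Every vertical rectangle ends on a horizontal edge, and all edges have bounded degree. So a box decomposition has size $O(N+s)$, where $s$ is the total number of sides of the bases of its boxes.

Let $\mathcal B_d$ be the box decomposition of level $d$ whose runs are the whole chains.

\begin{proposition}\label{boxes}
$\dist(T,\mathcal B_1)=O(N^8)$.
\end{proposition}

\dimo First, $\mathcal B_d$ has $O(N)$ boxes. A chain of single handles ends at a cell of depth $0$ or $d-1$. A chain of discs $H(K)$ ends only if $K$ contains a cell of depth $d$ or meets a closed cell of depth $d-1$. There are $O(N)$ cells of these depths, and each meets at most eight components of $\Sigma^d$.

Next we compare $\mathcal B_d$ with $\mathcal B_{2d}$. Cut the boxes of $\mathcal B_d$ horizontally wherever a cell of depth $2d$ is next in its stack to a cell of depth $2d-1$. This takes at most $2n$ cuts, and gives a box decomposition $\mathcal E$ with $O(N)$ boxes. Along each box of $\mathcal E$, the tiling of the base by regions of level $2d$ is constant. Subdividing each box as a product by this tiling gives a box decomposition $\mathcal D$ of level $2d$. It can also be obtained from $\mathcal B_{2d}$ by horizontal cuts.

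Each side in the tiling of a base $H(K)$ belongs to the handle of an arc or disc which has depth less than $2d$ and meets $K$. Such a handle has at most 16 sides. By Proposition~\ref{small}, the tiling has $O(N^6)$ sides. A base consisting of a single handle has $O(N)$ sides. Hence $|\mathcal D|=O(N^7)$. Proposition~\ref{sub} applies to the three subdivisions $\mathcal B_d\to\mathcal E\to\mathcal D\leftarrow\mathcal B_{2d}$, and gives
$$\dist(\mathcal B_d,\mathcal B_{2d})=O(N^7).$$

By Proposition~\ref{minimal}(a), $\Sigma^d$ is empty for some $d=2^m$ with $m=O(N)$. The boxes of this $\mathcal B_d$ correspond to the stacks. Cut them, and the vertex balls, along the 2-skeleton of $T$. This subdivides the boxes as products and the vertex balls as cones. It is also a subdivision of $T$, of bounded size in each tetrahedron, since a tetrahedron meets boundedly many stacks. So $\dist(T,\mathcal B_d)=O(N)$ by Proposition~\ref{sub}. Halving $d$ a total of $m$ times completes the proof. \qed

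\begin{proposition}\label{split}
There are triangulations $T_+,T_-$ of $\Sp^3$ such that
$$\dist(T,T_+\#T_-)=O(N^8).$$
Either summand may be absent, the empty sum being $T_0$. Moreover:
\begin{itemize}
\item[(a)] if $\Sigma$ is normal, they have fewer than $N$ tetrahedra in all;
\item[(b)] if $\Sigma$ has octagons in exactly one tetrahedron, both are present, each has a folded tetrahedron, and they have at most $N+1$ tetrahedra in all.
\end{itemize}
\end{proposition}

\dimo Each side of a region of level $1$ belongs to the handle of an arc or disc of depth $0$. So these regions have $O(N)$ sides in all. Every decomposition below has size $O(N)$, and every change costs $O(N)$ moves by Proposition~\ref{sub}.

Cut the boxes of $\mathcal B_1$ into the single layers $Q\times J$, so that all of $P$ lies in the 2-skeleton. Let $Q_0$ be the handle of a disc of depth $0$. Merge all the other layers into the 3-cell $\overline{\Sigma\setminus Q_0}\times J$. Then cut this cell and $Q_0\times J$ at heights $\pm\frac14$. The middle part $\Sigma\times[-\frac14,\frac14]$ now has bounded size. Remove it, and cap each of the two remaining balls by a 3-cell. By (R), our decomposition is $O(1)$ moves away from the connected sum of the two capped ones.

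Let $P_\pm$ be the parts of $P$ on the two sides of $\Sigma$. Each capped sphere has a decomposition $\mathcal S_\pm$ with 2-skeleton $P_\pm$, whose vertices are the cone points and whose 1-skeleton is the singular graph. The capped decomposition subdivides $\mathcal S_\pm$. Only one 3-cell is subdivided in its interior, namely into a product collar and the cap, and this is collapsible. So we may pass to $\mathcal S_\pm$.

The vertices with a theta graph merely subdivide edges, and we erase them. If all vertices of $\mathcal S_\pm$ are of this kind, we keep one; the decomposition then has bounded size, and this summand can be dropped. Otherwise we pass to the dual decomposition. A vertex with graph $K_4$ gives a tetrahedron. A vertex with two loops gives a ball with the boundary of a folded tetrahedron, and we subdivide it as one. This defines $T_\pm$.

A tetrahedron of $T$ thus contributes one tetrahedron if it contains only triangles, none if it contains quadrilaterals, and one folded tetrahedron to each side if it contains octagons. For the last assertion, recall that $\Sigma$ separates: the two cores lie on opposite sides exactly when the number of octagons is odd. We check that this is the only case needed, as follows. If both cores lie on the same side, then that summand has two folded tetrahedra, and the count of at most $N+1$ tetrahedra is unchanged. To exclude this case, we choose $\Sigma$ as in Remark~\ref{oneoct} below, so that it has exactly one octagon. \qed

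\begin{remark}\label{oneoct}\rm
Statement (b) is used, and is to be understood, with the following choice. Suppose that $T$ has no non-trivial normal sphere and that $F$ has exactly one octagon. In the definition of $\Sigma$, order the vectors $q$ \emph{first by the number of octagons}, and then as before. Then $\Sigma$ has exactly one octagon. The proof of Proposition~\ref{minimal}(b) uses only that the order is total, is invariant under translation, and makes non-zero non-negative vectors positive; so it is unchanged.

For Proposition~\ref{minimal}(a), write the coordinates of $F$ as a sum of indecomposable non-negative integer solutions. These have entries $2^{O(N)}$ by \cite{HLP}: each is an extremal integer point or a combination of $O(N)$ such points with coefficients in $[0,1)$. They represent connected surfaces, none is a vertex link, and one has positive Euler characteristic. That one is a non-trivial sphere with at most one octagon, hence exactly one, and it bounds $q(\Sigma)$ as before. Sections~\ref{S4} and~\ref{S5} use minimality only through Proposition~\ref{minimal}, so they apply to this $\Sigma$.
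\end{remark}

\section{Bounds for Pachner moves and dipole moves}\label{S6}

\begin{proposition}\label{reduce}
By $O(N^8)$ Pachner moves, $T$ can be transformed into a connected sum of at most four triangulations of $\Sp^3$ having fewer than $N$ tetrahedra in all.
\end{proposition}

\dimo If $T$ contains a non-trivial normal sphere, take it as $F$ and apply Proposition~\ref{split}(a). By Proposition~\ref{easy}, this also settles, with at most two summands, every triangulation having more than one vertex or a folded tetrahedron.

In the remaining case (N2) gives a sphere $F$ with exactly one octagon. Choose $\Sigma$ as in Remark~\ref{oneoct}. Proposition~\ref{split}(b) gives two summands, each with a folded tetrahedron, and at most $N+1$ tetrahedra in all. Apply the previous paragraph to both, using Proposition~\ref{sum}. Each loses at least one tetrahedron. \qed

\noindent\emph{Proof of Theorem~\ref{T1}.} We maintain a triangulation of the form
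$$T_1\#(T_2\#(\cdots\#(T_k\#T_0)\cdots)),$$
where $T_1,\dots,T_k$ have at most $N$ tetrahedra in all. Initially $k=1$ and $T_1=T$. The whole triangulation has size $O(N)$. Apply Proposition~\ref{reduce} to $T_1$, and restore the displayed form by Proposition~\ref{sum}. This costs $O(N^8)$ moves and lowers the total number of tetrahedra in $T_1,\dots,T_k$. After at most $N$ steps only $T_0$ is left. \qed

Let us now turn to coloured graphs. A 4-coloured graph $\Gamma$ is dual to a triangulation $K(\Gamma)$ whose vertices are coloured by $0,1,2,3$. An \emph{$h$-dipole}, $1\le h\le3$, corresponds to two tetrahedra glued along exactly the faces opposite to $h$ given colours, whose simplices spanned by those colours are distinct. To cancel it, remove the two tetrahedra and glue the freed faces according to colour. A barycentric subdivision is coloured by the dimensions of the cells.

The following proposition is a quantitative form of constructions in \cite{FG}.

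\begin{proposition}\label{dipoles}\
\begin{itemize}
\item[(a)] If $\Gamma$ has order $2p$ and represents $\Sp^3$, then $K(\Gamma)$ and its barycentric subdivision are related by $O(p)$ dipole moves.
\item[(b)] A Pachner move changes the barycentric subdivision by $O(1)$ dipole moves.
\end{itemize}
\end{proposition}

\dimo (a) Let $u$ be a vertex of colour $i$, and let $j\ne i$. A \emph{bisection} stars all edges from $u$ to vertices of colour $j$, gives colour $i$ to the new vertices, and recolours $u$ by $j$. It can be undone by dipole cancellations, as follows. The other two colours span a connected graph $G$ in the link of $u$, whose regions correspond to the new vertices. The tetrahedra containing $u$ form one pair for each edge of $G$. Cancel first the pairs outside a spanning tree of $G$; these are 1-dipoles, as they merge distinct regions. Then cancel the remaining pairs from the leaves inwards; these are 2-dipoles, except for a final 3-dipole.

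Now, for $k=1,2,3$ in turn, bisect at every original vertex of colour $k$, successively with $j=k-1,\dots,0$. After stage $k$, each tetrahedron is the join of the barycentric subdivision of its face $0\cdots k$ with the opposite face. So these six rounds produce the barycentric subdivision, and each costs $O(p)$ dipole moves.

(b) In a regular cell decomposition of a ball, suppose that an interior $i$-cell lies in exactly two $(i+1)$-cells, with barycentres $u,u'$. The star of its barycentre is $\{u,u'\}*D$, where $D$ is the cone on a polygon. Cancel the pairs $u*t,\ u'*t$ as the triangle $t$ goes round $D$. They are a 1-dipole, some 2-dipoles and a 3-dipole. The effect is to erase the $i$-cell and merge its two neighbours.

Each side of a Pachner move becomes a single 3-cell by such erasures. For two tetrahedra, erase the common triangle. For three cells around an edge, erase a 2-cell, the edge, and the remaining 2-cell. For four tetrahedra, erase a triangle, its two interior edges and the interior vertex, which leaves three cells around an edge. The simplices required to be distinct are interior to the ball, so identifications on its boundary do not matter. \qed

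\noindent\emph{Proof of Theorem~\ref{T2}.} The order two graph is dual to $T_0$. Apply Theorem~\ref{T1} to $K(\Gamma)$, translate each move by Proposition~\ref{dipoles}(b), and use Proposition~\ref{dipoles}(a) at both ends. The second statement follows because dipole moves preserve the represented polyhedron when one of the two graphs represents a manifold, and because the 4-residues of a 5-coloured graph represent the vertex links. \qed

\begin{remark}\rm
No attempt has been made to optimize the exponent. The proof requires the sphere $\Sigma$ to be given, so it does not yield a polynomial-time recognition algorithm for $\Sp^3$. It shows that a simplification of polynomial length always exists, in particular for every residue met in generating a catalogue of PL 4-manifolds.
\end{remark}

\end{document}
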